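\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\CP{{\mathbb C}{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\sE{{\mathsf E}}
\def\sB{{\mathsf B}}
\def\ga{{\mathfrak a}}
\def\bfw{{\bf w}}

\begin{document}

\title[Finiteness of Sasaki-Einstein Structures]{Closed Contact Manifolds Carry Only Finitely Many Deformation Classes of Sasaki-Einstein Metrics}
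\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed contact manifold carries at most finitely many deformation classes of Sasaki-Einstein structures. No assumption is made on dimension, regularity, symmetry or Liouville fillability. It follows that a smooth manifold with infinitely many such classes has infinitely many inequivalent contact structures, and that a sequence of Sasaki-Einstein manifolds of fixed dimension collapses precisely when each contact type occurs in it finitely often. The proof bounds the volume from below by the mean Betti number of a periodic Reeb flow, which we show to be a contact invariant.
\end{abstract}

\maketitle

\section{Introduction}

It has been known for some time that one smooth manifold can carry infinitely many families of canonical Sasaki metrics (see \cite{BG08} for the general theory). Boyer and T{\o}nnesen-Friedman \cite{BT14} found such families of constant scalar curvature (CSC) in every odd dimension greater than three, on toric contact structures that are told apart by their first Chern classes. In the Einstein case, where this class is torsion, there are infinitely many families on $S^2\times S^3$ \cite{GMSW04}, on $S^5$ \cite{CS19}, and on homotopy spheres of higher dimension \cite{LST22}. Finer invariants show that these examples too involve infinitely many contact structures \cite{AM12,BP14,BMvK16,LST22}. In each case this is found by a computation with the given examples.

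Two questions arise. Is it necessary to change the contact structure in order to obtain infinitely many families? And how much of the Riemannian geometry does the contact structure control? They are not settled by looking at one Sasaki cone, since a contact structure may support many CR structures, with non-conjugate tori of automorphisms. This is the bouquet phenomenon discussed in \cite{BP14,BT14}.

The purpose of this paper is to answer the first question for Sasaki-Einstein metrics, by showing that the contact structure controls the volume. Manifolds with a contact structure are closed, connected and of dimension $2n-1\geq 3$. We call two Sasakian structures $\cS=(\xi,\eta,\Phi,g)$ and $\cS'$ {\it deformation equivalent} if, after pulling back by a diffeomorphism, they are joined by a smooth path of Sasakian structures that all have the same contact form. The intermediate structures need not be Einstein.

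\begin{theorem}\label{main}
Let $(M,\cD)$ be a closed contact manifold. The Sasaki-Einstein structures on $M$ with contact bundle $\cD$ fall into finitely many deformation classes. In particular, their Reeb vector fields form finitely many orbits under the contactomorphism group, and their volumes take finitely many values.
\end{theorem}

There are two main ingredients, and neither uses the Einstein equation. We say that $\cS$ is {\it Fano} if its basic first Chern class satisfies $2\pi c_1^B=n[d\eta]_B$. Up to transverse homothety these are the positive Sasakian structures with $c_1(\cD)$ torsion. They include the Sasaki-Einstein structures, and they force $\pi_1(M)$ to be finite. Suppose that $M$ is simply connected and that $\cS$ is Fano and quasi-regular. Then $\xi$ generates an effective circle action, and the quotient is a Fano orbifold of some index $a$. We define the {\it mean Betti number}
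\begin{equation}\label{beta}
\beta(\cS)=\frac{1}{a}\sum_{\gamma\in S^1}\dim H_*(M^\gamma/S^1;\Q),
\end{equation}
where $M^\gamma$ is the fixed set of $\gamma$. The sum is finite. It is the dimension of the Chen-Ruan cohomology of the quotient.

\begin{theorem}\label{invthm}
Any two quasi-regular Fano structures on a simply connected contact manifold $(M,\cD)$ have the same mean Betti number.
\end{theorem}

A graded version is given in Theorem \ref{graded}. If $(M,\cD)$ admits a Fano structure, it admits a quasi-regular one, and we write $\beta(M,\cD)$ for the mean Betti number of the universal cover.

\begin{theorem}\label{volthm}
Every Fano structure on $(M^{2n-1},\cD)$, quasi-regular or not, satisfies
$$\frac{{\rm Vol}(M,g)}{{\rm Vol}(S^{2n-1})}\ \geq\ \frac{1}{|\pi_1(M)|\,\bigl(3n\cdot n!\,\beta(M,\cD)\bigr)^n}.$$
\end{theorem}

The diffeomorphism type gives no such bound, as the metrics $Y^{p,q}$ on $S^2\times S^3$ show. Theorem \ref{main} follows from Theorem \ref{volthm} and the boundedness theorem of Xu and Zhuang \cite{XZ24}, which takes a lower volume bound as its hypothesis. In fact we obtain

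\begin{corollary}\label{equiv}
For a collection of Sasaki-Einstein manifolds of fixed dimension the following are equivalent:
\begin{enumerate}
\item there are finitely many contactomorphism types among them;
\item $|\pi_1|$ and $\beta$ are bounded;
\item the volumes are bounded away from zero;
\item there are finitely many deformation classes among them.
\end{enumerate}
\end{corollary}

Here $(3)\Rightarrow(4)$ is essentially the theorem of Xu and Zhuang. The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are, to our knowledge, new. The earlier result closest in spirit is McLean's theorem \cite{McL16} that the contact link of an isolated canonical singularity determines its minimal discrepancy. That invariant does not bound the volume from below.

Theorem \ref{invthm} has the following background. The circle symmetry is expected to force the differential in Morse-Bott contact homology to vanish \cite{Bou02}, but a direct argument needs equivariant transversality. Rigorous computations typically rely on parity or on gaps in the degrees, as in the toric case \cite{AM12,AMM22} and in \cite{KvK16,BMvK16,GS26}, or else pass to the mean Euler characteristic. The latter cannot bound the volume, see Example \ref{quadrics}. We work instead with Floer homology on a resolution of the cone, as McLean and Ritter \cite{MR18} did for crepant resolutions. Our resolution is not crepant, and we recover a $\Z$-grading by counting only those cylinders that avoid the zeros of the holomorphic volume form. We then make the theory equivariant under both loop rotation and the Reeb circle, and exclude cancellation by an argument modelled on the equivariant perfection of Atiyah and Bott \cite{AB83}. This occupies Sections \ref{floersec} and \ref{invsec}. In Section \ref{volsec} we pass from $\beta$ to the volume by adapting Koll\'ar's effective base point freeness \cite{Kol93} to orbifolds.

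\section{Fano Cones}\label{conesec}

\subsection{The Cone and its Volume}
We recall some standard facts from \cite{BG08,MSY08,vC11,CS18,CS19}. Let $\cS$ be Fano. The K\"ahler cone $X^\circ=(0,\infty)\times M$ has K\"ahler form $\frac12d(r^2\eta)$ and complex structure $J_0$. Adding the vertex $o$ gives a normal affine variety $X={\rm Spec}\,R$ of dimension $n$ with a log terminal singularity. The Reeb field acts on $R$ with nonnegative weights, and
\begin{equation}\label{volume}
V(\cS):=\frac{{\rm Vol}(M,g)}{{\rm Vol}(S^{2n-1})}=\lim_{w\to\infty}\frac{n!}{w^n}\dim R^{\leq w},
\end{equation}
where $R^{\leq w}$ is the span of the functions of weight at most $w$.

If $M$ is simply connected, $X^\circ$ has a nowhere vanishing holomorphic $n$-form $\Omega$. It is an eigenvector of the torus generated by $\xi$, and $L_\xi\Omega=in\Omega$. In the Lie algebra of this torus, $\xi$ is a limit of quasi-regular Reeb fields $\xi'$ with $L_{\xi'}\Omega=in\Omega$. The contact forms $\eta/\eta(\xi')$ belong to Fano structures with the same contact bundle, and their volumes tend to that of $\cS$.

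\subsection{The Quasi-Regular Case}\label{qrsec}
Now let $M$ be simply connected and $\cS$ quasi-regular. Let $\alpha$ be the positive multiple of $\eta$ whose Reeb flow $\phi_t$ is an effective action of $S^1=\R/\Z$, and write $\frac12r^2\eta=\rho\alpha$. With the convention $\omega(X_H,\cdot)=-dH$, the flow of $X_\rho$ on $X^\circ$ is $\phi_t$. The circle action extends to $\C^*$ and grades $R=\bigoplus_{k\geq0}R_k$. The index $a\in\Z^+$ is given by $\phi_t^*\Omega=e^{2\pi iat}\Omega$, so $\xi$ has weight $nk/a$ on $R_k$.

A {\it period} is a number $\tau>0$ such that $M^\tau={\rm Fix}(\phi_\tau)$ is not empty. Periods are rational and form finitely many classes modulo $\Z$. Let $\Sigma$ be a component of $M^\tau$, and let $e^{2\pi i\theta_j}$, $0\leq\theta_j<1$, be the eigenvalues of $d\phi_{-\tau}$ on $\cD|_\Sigma$. Put
$$\mu(\tau,\Sigma)=2a\tau+2(\theta_1+\dots+\theta_{n-1})-(n-1).$$
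The linearized flow is unitary, with determinant $e^{2\pi iat}$ with respect to $\Omega$. So this integer is the usual Morse-Bott degree shift, namely the Robbin-Salamon index minus $\frac12\dim(\Sigma/S^1)$, cf. \cite{KvK16}. Note that $|\mu(\tau,\Sigma)-2a\tau|<n$. We set
$$\cH_*(\cS)=\bigoplus_{\tau,\Sigma}H_{*-\mu(\tau,\Sigma)}(\Sigma/S^1;\Q),\qquad P_\cS(d)=\sum_{j\leq d}\dim\cH_j(\cS).$$
Replacing $\tau$ by $\tau+1$ raises $\mu$ by $2a$. Hence
\begin{equation}\label{growth}
P_\cS(d)=\tfrac12\beta(\cS)\,d+O(1)\qquad(d\to\infty).
\end{equation}

\section{Floer Homology on a Resolution of the Cone}\label{floersec}

We keep the assumptions of Section \ref{qrsec}. We take as known the basic analysis of Floer's equation: Fredholm theory, transversality, Gromov-Floer compactness, gluing and orientations \cite{SZ92,FHS95,HS95,MS12,Abo15}. We use it in the family form that underlies the Borel construction \cite{Hut08,SS10,BO17}. Loop rotation has been combined with a torus action on the target in \cite{LJ21}. What has to be proved here is that these constructions survive the removal of a divisor. No virtual techniques are needed.

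\subsection{The Resolution}
Let $Y\to X$ be a $\C^*$-equivariant resolution obtained by blowing up over $o$, whose exceptional set is a simple normal crossing divisor. Extend $\rho$ by zero over this set. Since $a>0$, the form $\Omega$ is square integrable near $o$, so it extends holomorphically to $Y$. Thus $\Delta={\rm div}\,\Omega$ is an {\it effective} divisor, whose support $|\Delta|$ lies in $\{\rho=0\}$.

There is an $S^1$-invariant K\"ahler form $\omega$ on $Y$ that equals $d(\rho\alpha)$ on $\{\rho\geq1\}$. To obtain it, embed $X$ equivariantly in some $\C^m$ and replace the potential $\rho$ near $o$ by its regularized maximum with $\epsilon(1+|z|^2)$. Then add a small multiple of an invariant curvature form, supported in $\{\rho<1\}$, of a relatively ample exceptional divisor.

Choose a smooth function $\psi(\rho)$ with $\psi=0$ for $\rho\leq1$, $\psi'>0$ for $\rho>1$, and $\psi=\rho$ for $\rho\geq2$. Put $\lambda=\psi(\rho)\alpha$. The {\it action} of a loop $x$ for a Hamiltonian $H$ is
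$$\cA_H(x)=\int x^*\lambda-\int_0^1H_t(x(t))\,dt.$$
A similar cut-off is used in \cite{MR18}.

\subsection{The Equivariant Floer Equation}
The torus $T^2$ acts on $S^1\times Y$ by $(\theta_1,\theta_2)(t,y)=(t-\theta_1,\phi_{\theta_2}y)$, and hence on loops. Let $G$ be either $T^2$ or its first factor $S^1$. Fix a large integer $N$, and let $\sE$ be $S^{2N+1}\times S^{2N+1}$ or $S^{2N+1}$, respectively. On $\sB=\sE/G$ take the sum $f$ of the standard perfect Morse functions on the factors $\CP^N$. Give $\sE\to\sB$ a product connection that is flat near the critical points.

A smooth function $H:Y\to[0,\infty)$ is {\it admissible} if it vanishes on $\{\rho\leq3\}$, is constant near infinity, and is $\phi_t$-invariant in the case $G=T^2$. A {\it window} for $H$ is an interval $I=(c,c')$, $0<c<c'\leq\infty$, whose endpoints are not actions of $1$-periodic orbits. {\it Floer data} are $G$-equivariant families $H_{z,t},J_{z,t}$, indexed by $(z,t)\in\sE\times S^1$, such that
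\begin{itemize}
\item $H_{z,t}-H$ is $C^\infty$-small and compactly supported in $\{\rho>3\}$;
\item $J_{z,t}$ is $\omega$-compatible, and equals $J_0$ on $\{1\leq\rho\leq3\}$, near infinity, and at the points of $|\Delta|$.
\end{itemize}

A {\it generator} is a $G$-orbit of pairs $(z,x)$, where $z$ lies over a critical point of $f$ and $x$ is a $1$-periodic orbit of $H_{z,t}$ with action in $I$. Such orbits lie in $\{\rho>3\}$, and generically they are nondegenerate. The degree of $(z,x)$ is the Morse index plus the Conley-Zehnder index of $x$ with respect to $\Omega$. A {\it trajectory} is a $G$-orbit of pairs $(z,u)$ converging to generators as $s\to\pm\infty$, where $z(s)$ is a horizontal lift of a gradient line of $f$, and $u:\R\times S^1\to Y$ solves
\begin{equation}\label{floer}
\partial_su+J_{z(s),t}\bigl(\partial_tu-X_{H_{z(s),t}}(u)\bigr)=0.
\end{equation}
All operations go from $s=+\infty$ to $s=-\infty$. We need four kinds of moduli spaces:
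\begin{enumerate}
\item[(i)] trajectories modulo translation, for the differential;
\item[(ii)] trajectories with $z(0)$ over a generic hyperplane of a factor of $\sB$, for cap products;
\item[(iii)] solutions for $s$-dependent data that converge exponentially at both ends, for continuation maps;
\item[(iv)] one-parameter families of (iii), and (iii) with the constraint of (ii) at a variable point $s$, for chain homotopies.
\end{enumerate}
In (iii) and (iv) the Hamiltonian is nonincreasing in $s$, up to a small error.

Since $d\lambda=\omega$ wherever the Hamiltonian is nonzero, \eqref{floer} gives
\begin{equation}\label{action}
\frac{d}{ds}\cA_{H_{z(s)}}(u(s,\cdot))=\int_0^1d\lambda(\partial_su,J\partial_su)\,dt-\int_0^1(\partial_sH_{z(s),t})(u)\,dt.
\end{equation}
The first integrand is nonnegative. Gradient lines of $f$ have bounded length, so the perturbation contributes arbitrarily little to the integral of the second term over $s$. Thus the action increases with $s$ up to a small error, and a sequence of solutions between generators can break only at orbits with action in $I$. The energy of $u$ differs by a bounded amount from
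$$\kappa(u)=\int u^*(\omega-d\lambda).$$
This number is locally constant on moduli spaces and additive under gluing. The maximum principle for $\rho$ confines all solutions to a compact set.

We record two further facts.
\begin{enumerate}
\item[(a)] A nonconstant $J_{z,t}$-holomorphic sphere lies in $\{\rho\leq1\}$, by Stokes' theorem for $d\lambda$. It meets $\{\rho<1\}$, since $\omega$ is exact on $\{\rho\geq1\}$.
\item[(b)] There is $\hbar>0$ such that a solution whose ends differ in action by less than $\hbar$ stays in $\{\rho>2\}$, and so has $\kappa=0$. Indeed, otherwise it crosses $\{2\leq\rho\leq3\}$ as a $J_0$-holomorphic curve, and the monotonicity lemma bounds the integral of the first term of \eqref{action} from below.
\end{enumerate}

\subsection{Compactness}
The {\it formal dimension} of a moduli space is the dimension computed from the degrees of its ends, as if $\Omega$ had no zeros. Since $\Delta$ is the divisor of a section of $K_Y$, the true expected dimension at $u$ is
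\begin{equation}\label{dim}
\text{formal dimension}-2\,u\cdot\Delta.
\end{equation}

\begin{lemma}\label{compact}
For generic data the following holds in each of the cases (i)--(iv). Consider a sequence of solutions that avoid $|\Delta|$, have bounded $\kappa$, and lie in a moduli space of formal dimension at most one. Then a subsequence converges, without bubbling, to a possibly broken solution that avoids $|\Delta|$.
\end{lemma}

\begin{proof}
Let $w$ be a local holomorphic equation of a component of $\Delta$. Near $|\Delta|$ the Hamiltonian vanishes and $J-J_0=O(|w|)$. So a solution $u$ satisfies $|\bar\partial(w\circ u)|\leq C|w\circ u|$ locally. Its ends lie outside $|\Delta|$, so by the Carleman similarity principle it meets $\Delta$ in isolated points with positive multiplicities. The same holds for a holomorphic sphere $v$ that is not contained in $|\Delta|$. For such a sphere
\begin{equation}\label{c1}
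c_1(v)=-v\cdot\Delta\leq0.
\end{equation}

We impose two genericity conditions. The first is that all moduli spaces of solutions are regular, whether or not the solutions meet $|\Delta|$. As $G$ acts freely on $\sE$, equivariance places no restriction on local perturbations. The ends of every solution lie in $\{\rho>3\}$, where the data may be varied, so the usual argument applies.

The second condition concerns configurations made of a solution $(z,u)$, a point $(s_0,t_0)$, and a simple sphere $v\not\subset|\Delta|$ that is holomorphic for the almost complex structure at $(s_0,t_0)$ and satisfies $v(\infty)=u(s_0,t_0)$. We require that these are cut out transversally. By (a), the sphere has injective points in $\{\rho<1\}\setminus|\Delta|$. There $J$ is unconstrained, and varying it makes the linearized equation for $v$ surjective. Variations of the data in $\{\rho>3\}$ do not affect $v$. By unique continuation they make the linearized equation for $u$, together with evaluation at $(s_0,t_0)$, surjective, as in \cite[Section 3.4]{MS12}. So the second condition is generic too. If $u$ lies in a moduli space of dimension $e$, these configurations modulo ${\rm Aut}(\CP^1,\infty)$ form a manifold of dimension
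$$e+2+(2n+2c_1(v)-4)-2n\leq e-2,$$
by \eqref{c1}. Hence there are none when $e\leq1$.

Now pass to a Gromov-Floer limit of the sequence. It consists of a chain of solutions $u_1,\dots,u_l$, with trees of spheres attached. By (a), no sphere is attached to a trivial cylinder, so trivial cylinders may be omitted. The formal dimensions $e_i$ of the pieces depend only on their ends, and so $\sum e_i\leq1-(l-1)$, whatever the bubbles are. By regularity and \eqref{dim}, $e_i\geq2\,u_i\cdot\Delta\geq0$. Therefore $e_i\leq1$ and $u_i\cdot\Delta=0$, which means that $u_i$ avoids $|\Delta|$.

If a tree were attached to $u_i$, one of its nonconstant spheres would pass through the point of attachment. This sphere is then not contained in $|\Delta|$, and the simple sphere that it covers gives a configuration of the kind just excluded.
\end{proof}

\subsection{The Floer Groups}
Let $\Lambda$ be the Novikov field of series $\sum n_i{\sf t}^{\kappa_i}$, where $n_i\in\Q$, $\kappa_i\to\infty$ and ${\sf t}$ has degree zero. We count the rigid solutions that avoid $|\Delta|$, with signs and with weight ${\sf t}^{\kappa(u)}$. Gluing solutions that avoid $|\Delta|$ gives solutions that avoid $|\Delta|$. Together with Lemma \ref{compact}, this shows that the one-dimensional moduli spaces have exactly their usual boundaries. We obtain $\Z$-graded $\Lambda$-vector spaces $HF^{G,I}_*(H)$, independent of the Floer data, with the following properties.

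\begin{enumerate}
\item[(F1)] Adjacent windows give long exact sequences
$$\cdots\to HF_j^{G,(c,c')}\to HF_j^{G,(c,c'')}\to HF_j^{G,(c',c'')}\xrightarrow{\ \partial\ }HF_{j-1}^{G,(c,c')}\to\cdots.$$
\item[(F2)] Each $e\in H^2(\sB;\Q)$ acts by a cap product of degree $-2$, which commutes with the maps in (F1).
\item[(F3)] For $H\leq K$ and a common window $I$ there are continuation maps $HF^{G,I}(H)\to HF^{G,I}(K)$, compatible with composition and with (F1). Such a map is an isomorphism if $H$ and $K$ are joined by a monotone path of admissible functions for all of which $I$ is a window.
\item[(F4)] $\dim HF^{T^2,I}_d(H)\leq\sum_{j\geq0}\dim HF^{S^1,I}_{d-2j}(H)$.
\end{enumerate}
The last assertion of (F3) follows, as in \cite{BPS03}, by cutting the path into steps so short that the reversed continuation maps also respect the window. For (F4), filter the complex by the Morse index on the second factor of $\CP^N\times\CP^N$. The graded pieces are $S^1$-equivariant complexes of $H$, shifted by $0,2,\dots,2N$.

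These groups may depend on $Y$. We shall compare two Sasakian structures inside the same $Y$, so this does not matter.

\section{The Contact Invariance of the Mean Betti Number}\label{invsec}

Let $\cS'$ be a second quasi-regular Fano structure on $(M,\cD)$. Passing to the conjugate structure $(-\xi',-\eta',-\Phi',g')$ does not change $\cH_*(\cS')$, so we may assume that $\alpha'$ is a positive multiple of $\alpha$ at each point. We identify the two cones symplectically by the equation $\rho'\alpha'=\rho\alpha$. Then $\rho/C\leq\rho'\leq C\rho$ for some $C\geq 1$. The two volume forms define the same Conley-Zehnder indices, since $H^1(M;\Z)=0$. Throughout this section, $Y$ is the resolution of the cone of $\cS$.

\subsection{Radial Hamiltonians}
Let $\sigma>0$ be a number that is not a period, and let $\epsilon_0>0$ be a small constant depending only on the Sasakian structure. A {\it profile of slope $\sigma$} is a smooth nondecreasing function $h$ such that, for some $3\leq\rho_0<\rho_1<\rho_2$,
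\begin{itemize}
\item $h=0$ for $\rho\leq\rho_0$;
\item on $[\rho_0,\rho_1]$ we have $0\leq\rho h''\leq\epsilon_0$, and $h''>0$ wherever $h'$ is a period;
\item $h'=\sigma$ on $[\rho_1,\rho_2]$, and $h$ is concave on $[\rho_2,\rho_2+1]$ and constant afterwards.
\end{itemize}
The nonconstant orbits of $h(\rho)$ lie on the levels where $h'$ is a period, and have action $\rho h'-h$. Let $\tau_*$ be the largest period below $\sigma$. The orbits in the concave part have action at most $(\rho_2+1)\tau_*-\sigma(\rho_2-\rho_1)$, and we always take $\rho_2$ so large that this is negative. The orbits of positive action are then
$$x_p(t)=\phi_{\tau t}(p),\qquad p\in\{\rho_\tau\}\times M^\tau,$$
where $\tau<\sigma$ is a period and $\rho_\tau\in(\rho_0,\rho_1)$ solves $h'(\rho_\tau)=\tau$. Their action increases strictly with $\tau$. The element $(\theta_1,\theta_2)\in T^2$ acts on this family of orbits by
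\begin{equation}\label{act}
p\mapsto\phi_{\tau\theta_1+\theta_2}(p).
\end{equation}

The next result is the family version of a familiar Morse-Bott computation, cf. \cite{Poz99} and \cite[Appendix B]{KvK16}.

\begin{proposition}\label{local}
Let $H=h(\rho)$, and let $I$ be a window that contains the action belonging to the period $\tau$ and no other. Then, compatibly with cap products,
$$HF^{G,I}_*(H)\cong\bigoplus_{\Sigma\subset M^\tau}H_{*-\mu(\tau,\Sigma)}(\sE\times_G\Sigma;\Lambda).$$
For $G=S^1$ the same holds, with $\cS'$ in place of $\cS$, for an admissible function $h(\rho')$ with $h$ a profile for $\cS'$.
\end{proposition}

\begin{proof}
Choose a generic $G$-invariant function $k_z(p)$ on $\sE\times M^\tau$ that is horizontally constant near the critical points of $f$. Let ${\rm pr}$ be the equivariant normal projection from a neighborhood of $\{\rho_\tau\}\times M^\tau$ to $M^\tau$, and let $\chi$ be an invariant cut-off function in this neighborhood. For small $\delta>0$ we take
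$$H_{z,t}=h(\rho)-\delta\chi\cdot k_z\circ\phi_{-\tau t}\circ{\rm pr},$$
and $J=J_0$ on the neighborhood. The actions in $I$ differ by $O(\delta)$. By (b), trajectories stay in $\{\rho>2\}$ and have energy $O(\delta)$. So as $\delta\to0$ all their loops $u(s,\cdot)$ approach the family $\{x_p\}$ in $C^\infty$, and $\partial_su\to0$ uniformly.

Write $u(s,t)=\phi_{\tau t}w(s,t)$. Then $w(s,t+1)=\phi_{-\tau}w(s,t)$, so $w$ is $m$-periodic in $t$, where $m$ is the denominator of $\tau$. Moreover $dw\to0$ uniformly as $\delta\to0$, and
$$\partial_sw+J_0(\partial_tw-X_{F_{z(s)}})=0,\qquad F_z=h(\rho)-\tau\rho-\delta k_z\circ{\rm pr}.$$
The function $F_z$ does not depend on $t$. Differentiate the equation in $t$, put $\zeta=\partial_tw$, and integrate $|\nabla_s\zeta+J_0\nabla_t\zeta|^2$ by parts over $\R\times\R/m\Z$. This gives
$$\|\nabla_t\zeta\|_{L^2}^2\leq\sup\bigl(|{\rm Hess}\,F_z|^2+{\rm const}\cdot|dw|^2\bigr)\,\|\zeta\|_{L^2}^2,$$
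where the supremum is taken along $w$. In a coordinate chart $\zeta$ has mean zero on each loop, so $\|\zeta\|_{L^2}\leq m\|\nabla_t\zeta\|_{L^2}$ for small $\delta$. Along $w$ we have $|{\rm Hess}\,F_z|\leq{\rm const}\cdot\epsilon_0+o(1)$, and $m$ is at most the largest order of an isotropy group. Hence $\zeta=0$ if $\epsilon_0$ and $\delta$ are small. (The same estimate on a single loop shows that the limits of $w$ are constant, so exponential convergence justifies the integration by parts.)

Thus $w(s)$ is fixed by $\phi_\tau$ and solves $\dot w=-\nabla F_{z(s)}$. Since $h''(\rho_\tau)>0$, this forces $\rho\equiv\rho_\tau$. So the trajectories are the flow lines on $\sE\times_GM^\tau$ of the horizontal lift of $\nabla f$ plus the fiberwise gradient of $\delta k$. This vector field is gradient-like for $f+\delta k$, and generically Morse-Smale. The linearization of \eqref{floer} splits into Fourier modes in $t$. On the nonzero modes it is invertible, because the Hessian is small. The zero mode is the Morse-theoretic operator plus an invertible operator in the $\rho$-direction. So the data are regular. The Floer complex with its cap products is therefore the Morse complex of $\sE\times_GM^\tau$, shifted by $\mu(\tau,\Sigma)$, with coefficients in the local system of orientation lines of the orbits $x_p$.

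This local system is trivial. Indeed, the asymptotic operator of $x_p$ is the sum of a fixed operator on the span of $\partial_\rho$ and $\xi$ and an operator on $x_p^*\cD$. The latter is complex linear, because $\phi_t$ preserves $J_0$. Complex orientations trivialize the system on $\Sigma$, and hence on $\sE\times_G\Sigma$, since $\sB$ is simply connected.

For $h(\rho')$ and $G=S^1$ we argue in the same way, taking $J$ to be the complex structure of $\cS'$ near the orbits.
\end{proof}

Since $\sE$ is $2N$-connected, $H_j(\sE\times_G\Sigma)$ is the equivariant homology $H^G_j(\Sigma)$ for $j\leq2N$. For $G=S^1$ the action \eqref{act} is locally free, so $H^{S^1}_*(\Sigma;\Q)=H_*(\Sigma/S^1;\Q)$.

\subsection{Absence of Cancellation}
We write $HF^{G,+}$ for $HF^{G,(\epsilon,\infty)}$, where $\epsilon>0$ is smaller than all the positive actions that occur. Fix $d$, and choose $\sigma$ so large that
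\begin{equation}\label{sigma}
\mu(\tau,\Sigma)>d+1\quad\text{for all periods }\tau>\sigma.
\end{equation}
Let $\tau_1<\dots<\tau_l$ be the periods below $\sigma$, and take $2N\geq d+1+n+2nl$.

\begin{proposition}\label{perfect}
If $h$ is a profile of slope $\sigma$ and $H=h(\rho)$, then
$$P_\cS(d)\leq\sum_{j\leq d}\dim HF^{S^1,+}_j(H).$$
\end{proposition}

\begin{proof}
We work with $G=T^2$. Write $\tau_i=k_i/m_i$ in lowest terms. By \eqref{act}, $T^2$ acts on a component $\Sigma$ of $M^{\tau_i}$ through the primitive character $k_i\theta_1+m_i\theta_2$, followed by a locally free circle action. Let $e_i\in H^2(BT^2;\Q)$ be the class of this character. No two of the $e_i$ are proportional. Splitting off the kernel of the character gives
\begin{equation}\label{free}
H^*_{T^2}(\Sigma;\Q)=H^*(\Sigma/S^1;\Q)[y],\qquad\deg y=2.
\end{equation}
The class $e_i$ maps into $H^2(\Sigma/S^1;\Q)$, so $e_i^n$ acts as zero. For $j\neq i$, the class $e_j$ maps to a nonzero multiple of $y$ plus an element of $H^2(\Sigma/S^1;\Q)$. So multiplication by $e_j$ is injective, and dually the cap product with $e_j$ is surjective on $H_*^{T^2}(\Sigma;\Q)$.

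Let $A_i$ be the Floer homology in a window containing only the period $\tau_i$. Let $B_i$ be the Floer homology in a window containing exactly $\tau_1,\dots,\tau_i$, with $B_0=0$. By (F1) there are long exact sequences
$$\cdots\to B_{i-1}\to B_i\to A_i\xrightarrow{\ \partial\ }B_{i-1}\to\cdots.$$
Proposition \ref{local} shows that $e_i^n$ annihilates $A_i$. By induction, the operator $\Pi_i=e_1^n\circ\dots\circ e_i^n$ annihilates $B_i$.

On the other hand, every $x\in A_i$ of degree at most $d+1$ has the form $\Pi_{i-1}x'$. This follows from the surjectivity above, since by the choice of $N$ only equivariant homology in degrees at most $2N$ is involved. Hence
$$\partial x=\Pi_{i-1}\partial x'=0.$$
So $HF^{T^2,+}(H)=B_l$ is isomorphic to $\bigoplus_iA_i$ in degrees at most $d$. Now \eqref{free} and \eqref{sigma} give
$$\dim HF^{T^2,+}_d(H)+\dim HF^{T^2,+}_{d-1}(H)=P_\cS(d),$$
and (F4) finishes the proof.
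\end{proof}

\subsection{Comparison of Two Sasakian Structures}
In view of \eqref{growth}, the following result contains Theorem \ref{invthm}.

\begin{theorem}\label{graded}
Let $\cS$ and $\cS'$ be quasi-regular Fano structures on a simply connected contact manifold $(M,\cD)$. Then $\cH_*(\cS)\cong\cH_*(\cS')$ as graded vector spaces.
\end{theorem}

\begin{proof}
Keep $d,\sigma$ and $N$ as above. We construct admissible functions
$$H=h(\rho),\qquad H^-=h(\rho-L),\qquad K=h_K(\rho'),\qquad H^+=h^+(\rho)$$
such that $H^-\leq H\leq H^+$ and $H^-\leq K\leq H^+$. Here $h$ is a profile of slope $\sigma$, and $h_K$ is a profile for $\cS'$ of slope $\sigma'>C\sigma$. The profile $h^+$ has slope $\sigma^+>C\sigma'$ and agrees with $h$ for $\rho\leq\rho_1$.

First let all three profiles continue linearly to infinity. Choose the convex parts of $h$ and $h^+$, then that of $h_K$ with $\rho_0(h_K)\geq C\rho_1(h^+)$, and then $L\geq C\rho_1(h_K)$. All the inequalities hold at this stage, because a function of this shape satisfies $\sigma(\rho-\rho_1)_+\leq h(\rho)\leq\sigma(\rho-\rho_0)_+$ with its own constants. Next flatten $h$, so far out that the orbits in the concave part of $h(\rho-s)$ have negative action for all $0\leq s\leq L$. Finally flatten $h_K$ and then $h^+$, each sufficiently far out. The inequalities are preserved.

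Now take $G=S^1$. The map $HF^+(H^-)\to HF^+(H)$ is an isomorphism by (F3), since along the path $h(\rho-s)$ the positive actions stay above $\epsilon$ and the others stay nonpositive.

Choose $c$ so that the orbits of $H^+$ with action in $(\epsilon,c)$ are those of the periods $\tau_1,\dots,\tau_l$ in the convex part. They are exactly the orbits of $H$ of positive action, and $H=H^+$ near them. In a window containing only $\tau_i$, continuation solutions from $H$ to $H^+$ have small energy by \eqref{action} and (b). So they stay near these orbits, where the homotopy can be taken constant, and the continuation map is the identity. By (F1) and the five lemma, $HF^+(H)\to HF^{(\epsilon,c)}(H^+)$ is an isomorphism. Furthermore, $HF_j^{(c,\infty)}(H^+)=0$ for $j\leq d+1$, by \eqref{sigma}, Proposition \ref{local} and (F1).

It follows that $HF^+_j(H^-)\to HF^+_j(H^+)$ is injective for $j\leq d$. This map factors through $HF_j^+(K)$. Therefore
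$$P_\cS(d)\leq\sum_{j\leq d}\dim HF^+_j(H)\leq\sum_{j\leq d}\dim HF^+_j(K)\leq P_{\cS'}(d).$$
The first inequality is Proposition \ref{perfect}, and the last follows from (F1) and Proposition \ref{local} for $\cS'$. Repeating the argument on a resolution of the cone of $\cS'$ gives the opposite inequality. So $P_\cS(d)=P_{\cS'}(d)$ for all $d$.
\end{proof}

\section{The Volume Estimate}\label{volsec}

We return to a single quasi-regular Fano structure on a simply connected $M$. Let $\Gamma\subset\C^*$ be the finite set of elements that have a fixed point in $X^\circ$, and put $\nu=|\Gamma|$. Each element of $\Gamma$ contributes at least one to the sum in \eqref{beta}, so
\begin{equation}\label{nu}
\nu\leq a\,\beta(\cS).
\end{equation}
We shall produce many functions on $X$ whose degrees are bounded linearly in $\nu$. A bound in terms of the least common multiple of the isotropy orders would not suffice.

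\subsection{Hilbert Functions}
By a quasi-polynomial we mean a function on $\Z$ that is polynomial on each residue class modulo some integer.

\begin{lemma}\label{recurrence}
Let $Q$ be a finitely generated graded $R$-module of Krull dimension $j\geq1$. The quasi-polynomial that equals $\dim Q_k$ for large $k$ does not vanish at $j\nu$ consecutive integers.
\end{lemma}

\begin{proof}
The Hilbert series $\sum\dim Q_k\,q^k$ is a rational function whose poles in $\C^*$ have order at most $j$. Let $\gamma\in\C^*\setminus\Gamma$. The common zero set of the homogeneous functions $F$ with $\gamma^{\deg F}\neq1$ is the fixed set of $\gamma$, which is $\{o\}$. So $Q$ is finite over the algebra generated by finitely many such $F$. Its Hilbert series can then be written with denominator $\prod(1-q^{\deg F})$, and has no pole at $\gamma$.

The quasi-polynomial therefore has the form $\sum_{\gamma\in\Gamma}p_\gamma(k)\gamma^{-k}$ with $\deg p_\gamma<j$. It satisfies a monic linear recurrence of order $j\nu$. If it vanished at $j\nu$ consecutive integers, it would vanish at all larger ones, contrary to $j\geq1$.
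\end{proof}

The quotient $\cZ=X^\circ/\C^*$ is a projective orbifold with trivial generic isotropy. It has an ample orbibundle $L$ with $H^0(\cZ,kL)=R_k$ and $K_\cZ=-aL$. We need the Kawamata-Viehweg theorem in the following well known form.

\begin{lemma}\label{KV}
Let $\cW$ be a projective orbifold with trivial generic isotropy. Let $D$ be a divisor on $\cW$ with $D\equiv K_\cW+\Theta+A$, where $A$ is an ample $\Q$-divisor and $\Theta$ is a simple normal crossing $\Q$-divisor with coefficients in $[0,1)$. Then $H^i(\cW,D)=0$ for $i>0$.
\end{lemma}

\begin{proof}
Let $q:\cW\to S$ be the map to the underlying variety, with ramification divisor ${\rm Ram}$. The functor $q_*$ is exact, and $q_*\cO(D)=\cO_S(D_S)$ for a Weil divisor $D_S$ such that $D=q^*D_S+B$ and $0\leq B\leq{\rm Ram}$. Define $\Theta_S\geq0$ by $q^*\Theta_S=\Theta+{\rm Ram}-B$. Then $q^*(K_S+\Theta_S)=K_\cW+\Theta-B$, so $(S,\Theta_S)$ is klt. As $D_S-K_S-\Theta_S$ is ample, the vanishing theorem for klt pairs \cite[Theorem 1-2-5]{KMM87} applies.
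\end{proof}

\subsection{Effective Base Point Freeness}
For an integer $T\geq0$, let $\ga_T$ be the ideal generated by $R_1,\dots,R_T$, and let ${\rm Bs}(T)\subset X$ be its zero set.

\begin{proposition}\label{step}
Let $Z$ be an irreducible component of ${\rm Bs}(T)$ of dimension $j\geq1$. There is a homogeneous function of degree $k$, with $0<k\leq(n-j)T+j\nu$, that does not vanish identically on $Z$.
\end{proposition}

\begin{proof}
Suppose first that $Z=X$. Lemma \ref{KV} gives $\dim R_k=\chi(\cZ,kL)$ for $k\geq0$. The right side is a quasi-polynomial, and we apply Lemma \ref{recurrence} to $Q=R$.

Now let $j<n$. Take a log resolution $\pi:W\to X^\circ$ of $\ga_T$ by blowing up smooth $\C^*$-invariant centers, and let $\cW=W/\C^*$. Write
$$\ga_T\cO_W=\cO(-F),\qquad F=\sum r_iE_i,\qquad K_{W/X^\circ}=\sum k_iE_i,$$
where $\sum E_i$ has simple normal crossings. We use the same letters on $\cW$. At each point of $W$, the sheaf $\cO(-F)$ is generated by a homogeneous function of degree at most $T$. Since $L$ is nef on $\cW$, it follows that $TL-F$ is nef. Choose rational numbers $0<p_i<1$ such that $L-\sum p_iE_i$ is ample on $\cW$, and put
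$$c=\min\Bigl\{\frac{k_i+1-p_i}{r_i}\ :\ \pi(E_i)=Z\setminus\{o\}\Bigr\}.$$
This positive number is less than the log canonical threshold of $\ga_T$ at the generic point of $Z$. Blowing up $Z$ shows that the threshold is at most $n-j$. So $0<c<n-j$. After a small generic change of the $p_i$, we may assume that $cr_i+p_i$ is an integer for only one index $i=0$, which attains the minimum.

For $t\geq0$ let
$$D_t=\sum\bigl(k_i-\lfloor tr_i+p_i\rfloor\bigr)E_i,\qquad I_t=H^0(W,\cO(D_t)).$$
The positive part of $D_t$ is exceptional and $X$ is normal, so $I_t$ is a homogeneous ideal of $R$. Take a rational $c'$ slightly less than $c$. Then $D_{c'}=D_c+E_0$, and $E_0$ has coefficient zero in $D_{c'}$. Hence $I_c=I_{c'}\cap I_Z$, where $I_Z$ is the ideal of $Z$.

We claim that $I_{c'}\not\subset I_Z$. Suppose that $\pi(E_i)$ contains $Z\setminus\{o\}$. Then either $r_i=0$, or $\pi(E_i)=Z\setminus\{o\}$ because $Z$ is a component of ${\rm Bs}(T)$. In both cases $E_i$ has nonnegative coefficient in $D_{c'}$. So some homogeneous function vanishes on the image of the negative part of $D_{c'}$ but not on $Z$. A power of it lies in $I_{c'}$, which proves the claim. Thus $Q=I_{c'}/I_c$ is a nonzero ideal of $R/I_Z$, and has Krull dimension $j$.

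On $\cW$, with braces denoting fractional parts,
\begin{multline*}
kL+D_t-K_\cW-\sum\{tr_i+p_i\}E_i\\
\equiv(k+a-1-tT)L+t(TL-F)+\Bigl(L-\sum p_iE_i\Bigr).
\end{multline*}
This is ample when $k\geq tT$. By Lemma \ref{KV}, for all $k\geq cT$,
$$\dim Q_k=\chi(\cW,kL+D_{c'})-\chi(\cW,kL+D_c).$$
The right side is a quasi-polynomial in $k$, since a multiple of $L$ descends to the underlying variety. By Lemma \ref{recurrence}, $Q_k\neq0$ for some $k$ with $cT<k\leq cT+j\nu$.
\end{proof}

\begin{corollary}\label{bpf}
${\rm Bs}(3\,n!\,\nu)=\{o\}$.
\end{corollary}

\begin{proof}
Define $T_0=0$ and $T_{i+1}=iT_i+(n-i)\nu$. This sequence increases for $i\leq n$. If $i<n$ and $\dim{\rm Bs}(T_i)\leq n-i$, we apply Proposition \ref{step} to each component of dimension $n-i$ and obtain $\dim{\rm Bs}(T_{i+1})\leq n-i-1$. So ${\rm Bs}(T_n)=\{o\}$, and
$$T_n=(n-1)!\,\nu\sum_{i=0}^{n-1}\frac{n-i}{i!}<3\,n!\,\nu.$$
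\end{proof}

\begin{proof}[Proof of Theorem \ref{volthm}]
Passing to the universal cover multiplies the volume by $|\pi_1(M)|$, so we may assume that $M$ is simply connected. By the approximation in Section \ref{conesec} and Theorem \ref{invthm}, we may also assume that $\cS$ is quasi-regular. Put $T=3\,n!\,\nu$. By Corollary \ref{bpf}, $R$ is finite over the subalgebra generated by $R_1,\dots,R_T$. So there are $n$ algebraically independent homogeneous functions of degree at most $T$, that is, of $\xi$-weight at most $nT/a$. Counting monomials in these functions in \eqref{volume}, and using \eqref{nu}, we get
$$V(\cS)\geq\Bigl(\frac{a}{nT}\Bigr)^n=\Bigl(\frac{a}{3n\cdot n!\,\nu}\Bigr)^n\geq\bigl(3n\cdot n!\,\beta(M,\cD)\bigr)^{-n}.$$
\end{proof}

\section{The Finiteness Theorem}

The cone $(X,\xi)$ of a Sasaki-Einstein manifold is K-semistable \cite{CS18}. Equivalently, $\xi$ minimizes the normalized volume among all valuations centered at $o$ \cite{LX18}. The minimum, called the local volume of $X$, equals $n^nV(\cS)$. We use the following case of \cite[Theorem 1.1]{XZ24}.

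\begin{theorem}[Xu-Zhuang]\label{XZ}
Given $n$ and $\epsilon>0$, there are finitely many flat $\Q$-Gorenstein families $\cX\to B$ of klt singularities over bases of finite type, each with a fiberwise good action of a torus ${\mathbb T}$, with the following property. Every K-semistable Fano cone $(X,\xi)$ of dimension $n$ and local volume at least $\epsilon$ is isomorphic to $(\cX_b,\xi_b)$, for some fiber $\cX_b$ of one of the families and some Reeb vector $\xi_b$ of ${\mathbb T}$.
\end{theorem}

Here an action is good if it is effective and the vertex lies in every orbit closure. We translate this into Sasakian terms.

\begin{proposition}\label{classes}
The Sasaki-Einstein manifolds of dimension $2n-1$ with $V\geq\epsilon$ fall into finitely many deformation classes.
\end{proposition}

\begin{proof}
Stratify the bases in Theorem \ref{XZ}. We may then assume that each $B$ is smooth and connected, that $\cX$ is equivariantly embedded in $B\times\C^m$ with vertices $B\times\{0\}$, and that either all or none of the fibers are smooth away from the vertex. We discard the families of the second kind. It suffices to show that two Sasaki-Einstein structures whose cones are fibers $\cX_b,\cX_{b'}$ of one family are deformation equivalent.

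By flatness the dimensions of the ${\mathbb T}$-weight spaces are the same for all fibers. By the $\Q$-Gorenstein condition, so is the log discrepancy $A(\xi)$ of a Reeb vector. Thus all fibers have the same Reeb cone, with the same normalized volume function on it. Both $\xi_b$ and $\xi_{b'}$ minimize this function on the slice $A=n$, where it is strictly convex \cite{MSY08,LX18}. Hence $\xi_b=\xi_{b'}=:\xi$.

The weighted Sasakian structure on $S^{2m-1}$ with Reeb field $\xi$ restricts to the links $\cX_c\cap S^{2m-1}$, $c\in B$. These links form a smooth proper family with a fiberwise action of the compact torus. An equivariant trivialization along a path from $b$ to $b'$ gives a path of Sasakian structures with constant Reeb field.

On $\cX_b$ we now have two radius functions $r_0$ and $r_1$ with Reeb field $\xi$, one from the sphere and one from the Einstein metric. The K\"ahler potentials $(1-t)r_0^2+tr_1^2$ join the two Sasakian structures on the space of rays, again with constant Reeb field. The same holds at $b'$.

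So our two structures are joined by a path whose contact forms $\eta_t$ all have Reeb field $\xi$. Then $\dot\eta_t(\xi)=0$, and there is a vector field $Z_t\in\ker\eta_t$ with $d\eta_t(Z_t,\cdot)=-\dot\eta_t$. Pulling back by its flow makes $\eta_t$ constant.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{main} and Corollary \ref{equiv}]
In the corollary, $(1)\Rightarrow(2)$ follows from Theorem \ref{invthm}, $(2)\Rightarrow(3)$ from Theorem \ref{volthm}, and $(3)\Rightarrow(4)$ from Proposition \ref{classes}. The implication $(4)\Rightarrow(1)$ is clear. The first statement of Theorem \ref{main} is a case of $(1)\Rightarrow(4)$. For the second, note that the contact form determines the Reeb field and the volume, and that a diffeomorphism matching two contact forms for $\cD$ is a contactomorphism.
\end{proof}

\begin{remark}
Odaka \cite{Oda24} has constructed a proper moduli space of K-polystable Fano cones for each dimension and volume. By Theorem \ref{main}, the Sasaki-Einstein structures of a contact manifold lie in finitely many of these spaces. Also, a positive CSC Sasakian structure with $c_1(\cD)$ torsion is transversely homothetic to an Einstein one. So on such a contact manifold there are finitely many positive CSC rays of Reeb fields up to contactomorphism, even when all compatible CR structures are allowed.
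\end{remark}

\section{The $S^3_\bfw$ Joins and Other Examples}

Let $F$ be a Fano manifold of index $I_F$ and total Betti number $b(F)$, and let $M_F$ be the simply connected regular Fano Sasaki manifold over it. For relatively prime $w_1,w_2$ put $|\bfw|=w_1+w_2$, and let $l_1,l_2$ be the relatively prime positive integers with $l_2I_F=l_1|\bfw|$. The join $M_F\star_{l_1,l_2}S^3_\bfw$ of \cite{BT14,BT16} is simply connected. After a transverse homothety it is Fano, with quotient $F\times\CP^1[\bfw]$ of index $a=|\bfw|/l_2$. In \eqref{beta} the identity contributes $2b(F)$, and $|\bfw|-2$ further elements contribute $b(F)$ each. Hence
$$\beta(M_F\star_{l_1,l_2}S^3_\bfw)=l_2\,b(F).$$

\begin{example}
Taking $F=\CP^p$ gives those manifolds $M_{l_1,l_2,\bfw}$ of \cite{BT14} that have $c_1(\cD)=0$, and $\beta={\rm lcm}(p+1,|\bfw|)$. All the homology in \eqref{beta} has even degree here, so $\beta$ is twice the absolute value of the mean Euler characteristic.
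\end{example}

\begin{example}\label{quadrics}
Let $F$ be a smooth intersection of two quadrics in $\CP^5$. It is K\"ahler-Einstein \cite{AGP06}, with $I_F=2$, $b(F)=8$ and Euler characteristic zero. By \cite[Theorem 1.4]{BT16}, each of the $9$-manifolds $M_F\star_{l_1,l_2}S^3_\bfw$ has a Sasaki-Einstein structure whose contact structure is isotopic to that of the join. Every space $M^\gamma/S^1$ has $F$ as a factor, so the signed version of \eqref{beta}, which computes the mean Euler characteristic, vanishes for all $\bfw$. However, $\beta=8|\bfw|/\gcd(2,|\bfw|)$. By Corollary \ref{equiv} the volumes tend to zero as $|\bfw|\to\infty$. Thus Euler characteristics cannot replace Betti numbers in Theorem \ref{volthm}.
\end{example}

\begin{example}
The Brieskorn links with exponents $(2,2,2,2k)$ are Fano with $a=k+1$. The identity contributes $4$ to the sum in \eqref{beta}, and $k-1$ further elements contribute $2$ each. So $\beta=2$ for all $k$, while $V=2(k+1)^3/(27k^2)$ is unbounded. Hence the implication $(2)\Rightarrow(4)$ of Corollary \ref{equiv} fails for Fano structures that are not Einstein.
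\end{example}

We do not know whether the contact structure determines the volume of a Sasaki-Einstein metric uniquely. Our method also leaves open the case of CSC metrics for which $c_1(\cD)$ is not torsion, since the Floer groups then have no $\Z$-grading.

\end{document}
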